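\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{OldTheorem}{Theorem}
\renewcommand{\theOldTheorem}{\Alph{OldTheorem}}
\newtheorem{lemma}{Lemma}

\def\diam{\operatorname{diam}}
\def\Int{\operatorname{int}}
\def\capa{\operatorname{cap}}
\def\ZC{\mathbb C}
\def\ZD{\mathbb D}
\def\ZT{\mathbb T}
\def\NN{\mathcal N}
\def\FF{\mathcal F}

\begin{document}
\title{On exceptional sets of univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30D40, 30C35, 30C85, 30B30}
\keywords{Exceptional set, univalent function, prime end, logarithmic capacity, divergent Taylor series}

\begin{abstract}
We determine all the ways in which Carath\'eodory's four kinds of prime ends can be distributed on the unit circle under a conformal mapping. In particular, a set is exactly the set where some bounded univalent function has no radial limit, or where its Taylor series diverges, if and only if it is a $G_{\delta\sigma}$ set of zero logarithmic capacity. This is the exact converse of Beurling's theorem. We also show that a sense-preserving circle homeomorphism can be interpolated by a conformal mapping on any set of zero capacity.
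\end{abstract}
\maketitle

\section{Introduction}
A theorem that gives convergence outside a small set raises the question of which exceptional sets really occur. For Fatou's theorem this question goes back to Lusin and was settled by Kolesnikov \cite{Kol}: the sets where a bounded analytic function has no radial limit are exactly the $G_{\delta\sigma}$ null sets. Kahane and Katznelson \cite{KaKa} showed that the Fourier series of a continuous function can diverge on any null set. Karagulyan \cite{Kar1} proved a similar result for the Hilbert transform of an indicator function.

We consider this question for univalent functions on the unit disc $\ZD$. For a point $\zeta$ of the unit circle $\ZT$ denote by $C(f,\zeta)$ the cluster set of $f$ at $\zeta$ and by $\Pi(f,\zeta)$ its radial cluster set, both taken on the Riemann sphere. They are the impression and the set of principal points of the prime end of $f(\ZD)$ corresponding to $\zeta$. Carath\'eodory's classification of prime ends \cite{Car} divides $\ZT$ into four sets:
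\begin{align*}
U_1(f)&=\{\zeta:\ \Pi(f,\zeta)\text{ is a point},\ \Pi(f,\zeta)=C(f,\zeta)\},\\
U_2(f)&=\{\zeta:\ \Pi(f,\zeta)\text{ is a point},\ \Pi(f,\zeta)\neq C(f,\zeta)\},\\
U_3(f)&=\{\zeta:\ \Pi(f,\zeta)\text{ is not a point},\ \Pi(f,\zeta)=C(f,\zeta)\},\\
U_4(f)&=\{\zeta:\ \Pi(f,\zeta)\text{ is not a point},\ \Pi(f,\zeta)\neq C(f,\zeta)\}.
\end{align*}
Thus $f$ has a limit exactly on $U_1(f)$, and fails to have a radial limit exactly on $U_3(f)\cup U_4(f)$. Two classical theorems restrict these sets. Throughout the paper capacity means outer logarithmic capacity.

\begin{OldTheorem}[Beurling \cite{Beu}]\label{TA}
A univalent function has a finite radial limit at every point of $\ZT$ outside a set of zero capacity.
\end{OldTheorem}
\begin{OldTheorem}[Collingwood \cite{Col}]\label{TB}
The set $U_2(f)\cup U_4(f)$ is of the first category.
\end{OldTheorem}

The problem of describing the possible distributions of the four kinds is discussed by Piranian \cite{Pir1} and in the book of Collingwood and Lohwater \cite[Ch.~9]{CoLo}. Examples and partial results can be found there and in \cite{CoPi,Pir2}. Even the description of the radial divergence sets $U_3\cup U_4$ is listed as an open problem in \cite[Problem (4)]{Kar2}.

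The closest results we know are the following two. Danielyan and Totik \cite{DaTo} proved that the sets where the Hilbert transform of a continuous monotone function is infinite are the $G_\delta$ sets of zero capacity. It follows that each such subset of $\ZT$ is the set where some starlike function has an infinite radial limit. Starlike functions, however, have no prime ends of the third or fourth kind. Bishop \cite{Bis} proved that a compact subset of $\ZT$ is an interpolation set for conformal mappings if and only if it has zero capacity.

Our main result solves the distribution problem. Apart from Theorems \ref{TA} and \ref{TB}, the only restrictions are on the Borel classes of the sets.

\begin{theorem}\label{T1}
Let $E_1,E_2,E_3,E_4$ be disjoint, possibly empty, sets with union $\ZT$. There exists a univalent function $f$ on $\ZD$ with $U_k(f)=E_k$, $k=1,2,3,4$, if and only if
\begin{enumerate}[\rm (i)]
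\item $E_1$ is a $G_\delta$ set,
\item $E_1\cup E_3$ is a dense $G_\delta$ set,
\item $E_3\cup E_4$ is a $G_{\delta\sigma}$ set of zero capacity.
\end{enumerate}
Moreover, for any $\varepsilon>0$ one can choose $f$ so that $|f(z)-z|<\varepsilon$ on $\ZD$.
\end{theorem}

As a consequence we get the exact converse of Beurling's theorem, which answers the question from \cite{Kar2}, and a univalent counterpart of the Kahane--Katznelson theorem.

\begin{theorem}\label{T2}
For a set $E\subset\ZT$ the following are equivalent:
\begin{enumerate}[\rm 1)]
\item $E$ is a $G_{\delta\sigma}$ set of zero capacity;
\item $E$ is the set of all points where some univalent function has no radial limit;
\item $E$ is the set of all points where some bounded univalent function has no radial limit;
\item $E$ is the set of all points of $\ZT$ where the Taylor series of some bounded univalent function diverges.
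\end{enumerate}
\end{theorem}

In 2) it makes no difference whether infinite limits are admitted. Our method also removes the compactness assumption from Bishop's theorem when the data are given by a circle homeomorphism.

\begin{theorem}\label{T3}
For any set $E\subset\ZT$ of zero capacity and any sense-preserving homeomorphism $\gamma$ of $\ZT$ there exists a univalent function $f:\ZD\to\ZD$ such that
\begin{equation*}
\lim_{z\to\zeta}f(z)=\gamma(\zeta),\quad \zeta\in E.
\end{equation*}
\end{theorem}

The main difficulty is that drawing a domain with prescribed prime ends gives no control of their exact position on $\ZT$, while the prescribed sets may be everywhere dense. We proceed as follows. A starlike function sends the given set of zero capacity to infinity. Maps of this type are classical, and related potential-theoretic constructions appear in \cite{Bis,DaTo}. Independently, we build a model domain from a tree of rooms joined by gates. If the gates are narrow enough, the model is conformally equivalent to a radially slit plane that \emph{contains} the image of the starlike function. The composition of the two maps has the required behaviour exactly at the required points. This proves Theorem \ref{T1} on certain closed sets and half-open arcs. The general case is obtained by an infinite composition of such maps.

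\section{Intermediate results}
We use some standard facts on conformal mappings (see \cite[Ch.~2]{Pom}). By Lindel\"of's theorem, $\Pi(f,\zeta)$ is the intersection of the cluster sets of $f$ along all curves in $\ZD$ ending at $\zeta$. These cluster sets and $C(f,\zeta)$ are compact, connected and disjoint from $f(\ZD)$. Let $W\supset\ZD$ be a bounded simply connected domain and let $h$ map $W$ conformally onto $\ZD$, $h(0)=0$. Then $h$ takes curves ending at points of $\partial W$ to curves ending at points of $\ZT$, and different end points give different end points. Beurling's projection theorem (see \cite[Ch.~III]{GaMa}) and Koebe's distortion theorem give the well-known estimate
\begin{equation}\label{diam}
\diam h(\gamma)\le M(\diam\gamma)^{1/2}
\end{equation}
for every curve $\gamma\subset W$, where $M$ is an absolute constant.

We call $\zeta\in\ZT$ a \emph{simple point} of a bounded univalent function $f$ if the limit $f(\zeta)=\lim_{z\to\zeta}f(z)$ exists, and $f(z_j)\to f(\zeta)$ implies $z_j\to\zeta$. In other words, $C(f,\zeta)$ is a point that belongs to no other set $C(f,\zeta')$.

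Let $\lambda$ be the normalized Lebesgue measure on $\ZT$. For a probability measure $\nu$ on $\ZT$ without atoms put
\begin{gather*}
P_\nu(z)=\int\log\frac1{|z-t|}\,d\nu(t),\\
\varphi_\nu(z)=z\exp\Big(-2\int\log(1-z\bar t)\,d\nu(t)\Big),\qquad v_\nu=\frac{\varphi_\nu}{|\varphi_\nu|}.
\end{gather*}
Then $|\varphi_\nu(z)|=|z|e^{2P_\nu(z)}$, and $P_\lambda=0$ on $\overline\ZD$. The real part of $z\varphi_\nu'/\varphi_\nu$ is the Poisson integral of $\nu$, so $\varphi_\nu$ is univalent and $\varphi_\nu(\ZD)$ is starlike with respect to $0$. We need three properties of these functions.

\begin{enumerate}[(S1)]
\item The function $v_\nu$ extends continuously to $\overline\ZD\setminus\{0\}$, and its argument increases by $2\pi\nu(I)$ along an arc $I\subset\ZT$.
\item If $P_\nu(\zeta)<\infty$, then $\varphi_\nu$ has the radial limit $\varphi_\nu(\zeta)=e^{2P_\nu(\zeta)}v_\nu(\zeta)$. If $P_\nu(\zeta)=\infty$, then $\varphi_\nu(z)\to\infty$ as $z\to\zeta$ in $\ZD$.
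\item If $\nu\to\lambda$ weakly, then $\varphi_\nu(z)\to z$ locally uniformly in $\ZD$, and $v_\nu(z)-z/|z|\to0$ uniformly in $\overline\ZD\setminus\{0\}$.
\end{enumerate}
Property (S1) follows from dominated convergence and the formula for $\operatorname{Re}(z\varphi_\nu'/\varphi_\nu)$. Property (S2) holds because $r/|r\zeta-t|^2$ increases with $r$ and $P_\nu$ is lower semicontinuous. For (S3) integrate by parts: the function $t\mapsto\arg(1-z\bar t)$ has mean zero and variation at most $2\pi$, and the distribution functions of the measures converge uniformly.

If $\nu$ is positive on every arc, then by (S1) $v_\nu$ is a homeomorphism of $\ZT$. In this case
\begin{equation}\label{conv}
|z_j|\to1\ \text{ and }\ v_\nu(z_j)\to v_\nu(\zeta)\quad\text{imply}\quad z_j\to\zeta .
\end{equation}

The first lemma is a variant of a classical construction of potential theory (compare \cite{DaTo}).

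\begin{lemma}\label{L1}
Let $K\subset\ZT$ be compact and let $G\subset K$ be a nonempty set of zero capacity. There exists a probability measure $\mu$ on $\ZT$ without atoms such that $P_\mu=\infty$ on $G$, and $P_\mu$ is finite and continuous on $\overline\ZD\setminus K$.
\end{lemma}
\begin{proof}
Fix $j\ge1$. Take an open set $O\subset\ZT$ that contains $G$, lies in the $1/j$-neighbourhood of $K$ and satisfies $V=\log(1/\capa O)\ge2^j$. We may assume that every component of $O$ meets $G$. Exhaust $O$ by finite unions of closed arcs $F_i$. The potential of the equilibrium measure of $F_i$ equals $V_i=\log(1/\capa F_i)$ on $F_i$ and is at most $V_i$ everywhere, and $V_i\to V$.

Let $\mu_j$ be a weak limit point of these measures. Then $P_{\mu_j}\le V$, so $\mu_j$ has no atoms. Along a subsequence the potentials converge to $P_{\mu_j}$ in $L^1(\ZT)$, hence $P_{\mu_j}=V$ almost everywhere on $O$. The function $P_{\mu_j}$ is the Poisson integral of its boundary values and is continuous along each closed radius. So $P_{\mu_j}=V$ everywhere on $O$. The same holds at the end points of the components of $O$, since an arc is not thin at its end points \cite[Theorem 3.8.3]{Ran}. A point outside $K$ has a neighbourhood meeting only finitely many components of $O$, and there $P_{\mu_j}$ is constant on the support of $\mu_j$. By the continuity principle \cite[Theorem 3.1.3]{Ran}, $P_{\mu_j}$ is continuous outside $K$.

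Put $\mu=\sum_j2^{-j}\mu_j$. Then $P_\mu=\infty$ on $G$. On a compact subset of $\overline\ZD\setminus K$ the potentials $P_{\mu_j}$ are uniformly bounded, so $P_\mu$ is continuous there.
\end{proof}

A \emph{net} is a family $\NN=\bigcup_{n\ge1}\NN_n$ of open arcs obtained as follows. A finite set of at least three \emph{initial nodes} divides $\ZT$ into the arcs of the first generation $\NN_1$. Each $I\in\NN_n$ is divided by a \emph{node} $d_I$ into two arcs $I',I''\in\NN_{n+1}$, listed counterclockwise. The maximal length of the arcs of $\NN_n$ tends to zero. If $\zeta$ is not a node, $I_n(\zeta)$ denotes the arc of $\NN_n$ containing $\zeta$.

A \emph{system of rooms} for $\NN$ consists of pairwise disjoint simply connected domains $Q_I\subset\ZC\setminus\overline\ZD$ with bounded union, and pairwise disjoint closed circular arcs $\tau_I$, $I\in\NN$. Each $Q_I$ is bounded by finitely many segments and circular arcs, slits being allowed. We require the following.
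\begin{enumerate}[(R1)]
\item For $I\in\NN_1$ the arc $\tau_I$ has $\ZD$ on one side and $Q_I$ on the other. These arcs lie on $\ZT$ in the same cyclic order as the arcs $I$.
\item For $J=I',I''$ the arc $\tau_J$ has $Q_I$ on one side and $Q_J$ on the other. The arcs $\tau_I,\tau_{I'},\tau_{I''}$ lie in this order on the positively oriented boundary of $Q_I$.
\end{enumerate}
Given nonempty open subarcs $\sigma_I\subset\tau_I$, called \emph{gates}, we put
\begin{equation*}
W=\ZD\cup\bigcup_{J\in\NN}(Q_J\cup\sigma_J),\qquad W_I=\bigcup_{J\in\NN,\ J\subset I}(Q_J\cup\sigma_J).
\end{equation*}
Let $W^n$ be the union of $\ZD$ with the rooms and gates of the first $n$ generations. The sets $W^n$, and hence $W$, are simply connected domains. The gate $\sigma_I$ is a crosscut of $W$ that separates $W_I\setminus\sigma_I$ from $0$.

The next lemma is the key step. It says that on a set of zero capacity a univalent function can follow any system of rooms.

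\begin{lemma}\label{L2}
Let $\nu$ be a probability measure on $\ZT$ without atoms and positive on every arc, and let $Z=\{\zeta\in\ZT:\,P_\nu(\zeta)=\infty\}$. Let $\NN$ be a net with no nodes in $Z$. For any system of rooms for $\NN$ one can choose the gates and a univalent function $g:\ZD\to W$, $g(0)=0$, with the following properties.
\begin{enumerate}[\rm (a)]
\item Let $\zeta\in Z$. Then $z_j\to\zeta$ if and only if for every $n$ we have $g(z_j)\in W_{I_n(\zeta)}$ for all large $j$.
\item Let $\zeta\in Z$. There is a curve in $\ZD$ ending at $\zeta$ whose image under $g$ meets $W_I$ only if $\zeta\in I$.
\item Let $\zeta\in\ZT\setminus Z$. Then $g$ has a radial limit $g(\zeta)\in W$, and $g(\zeta)\in W_I$ only if $\zeta\in I$. If the restriction of $P_\nu$ to $\overline\ZD$ is continuous at $\zeta$, then $\zeta$ is a simple point of $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Choice of the gates.} For any choice of gates let $h$ map $W$ conformally onto $\ZD$ with $h(0)=0$, $h'(0)>0$. Then $I^*=\overline{h(W_I)}\cap\ZT$ is the closed arc cut off by the crosscut $h(\sigma_I)$. The set $h(Q_I)$ is the Jordan domain between the crosscuts $h(\sigma_I)$, $h(\sigma_{I'})$, $h(\sigma_{I''})$, which have six different end points. Conformal maps preserve the orientation of the boundary. So by (R1) and (R2) the arcs $I^*$ of one generation are disjoint and have the same cyclic order as the arcs $I$, and $(I')^*$, $(I'')^*$ lie in the interior of $I^*$.

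Two neighbouring arcs $I^*$ of generation $n$ are separated by the image of a piece of $\partial W^{n-1}$. This is either the piece of $\partial\ZD$ between two neighbouring arcs $\tau_J$, $J\in\NN_1$, or the piece of $\partial Q_J$ between $\tau_{J'}$ and $\tau_{J''}$ for some $J$ of generation less than $n$. The piece is approached from $\ZD$ or $Q_J$, respectively. Its harmonic measure at $0$ does not decrease when we pass from $W^{n-1}$ to $W$. Hence there is a number $\rho_n>0$, \emph{depending only on the gates of generations less than $n$}, such that each gap between the arcs $I^*$, $I\in\NN_n$, contains a point at distance at least $\rho_n$ from all these arcs.

We choose the gates generation by generation. For $I\in\NN_n$ put
\begin{equation*}
L_I=n+e^{2P_\nu(d_I)}+\rho_n^{-2}.
\end{equation*}
A crosscut of $\ZD$ of diameter $t<1$ separates from $0$ a set of diameter at most $2t$. So by \eqref{diam} we can take $\sigma_I$ so short that, whatever the other gates are, the number $t_I=\diam h(W_I)$ satisfies
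\begin{equation}\label{gate}
t_I<2^{-n},\qquad t_I^{-2\nu(I)}>8L_I.
\end{equation}

\emph{The slit plane.} The set $F=\bigcap_n\bigcup_{I\in\NN_n}I^*$ is a Cantor set. It carries a unique probability measure $\nu^*$ with $\nu^*(I^*)=\nu(I)$, $I\in\NN$, and $\nu^*$ has no atoms. If $z\in\overline{h(W_I)}$, then $|z|\ge1/2$, and \eqref{gate} gives
\begin{equation}\label{large}
|z|e^{2P_{\nu^*}(z)}\ge\frac12\cdot\frac14\,t_I^{-2\nu(I)}>L_I .
\end{equation}
In particular, $P_{\nu^*}=\infty$ on $F$.

The complementary arcs of $F$ correspond to the nodes. Namely, if $d$ is the common end point of $I,J\in\NN_n$, let $\Gamma_d$ be the component of $\ZT\setminus F$ containing the gap between $I^*$ and $J^*$. The $\nu^*$-measure between $\Gamma_{d_1}$ and $\Gamma_{d_2}$ equals the $\nu$-measure between $d_1$ and $d_2$. So by (S1) there is a constant $u\in\ZT$ such that
\begin{equation}\label{rot}
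v_{\nu^*}=u\,v_\nu(d)\ \text{ on }\overline{\Gamma_d}\quad\text{for every node } d.
\end{equation}
The function $\varphi_{\nu^*}$ is continuous on $\overline\ZD\setminus F$ and tends to infinity at the points of $F$. Therefore it maps $\Gamma_d$ onto a ray
\begin{equation*}
S_d=\{r\,u\,v_\nu(d):\ r\ge r_d\},\qquad r_d=\min_{\Gamma_d}|\varphi_{\nu^*}|>0,
\end{equation*}
and the boundary of $\varphi_{\nu^*}(\ZD)$ in $\ZC$ is the union of these rays. Let $I\in\NN_n$ have end points $d_1,d_2$. The inclusion $\Gamma_{d_I}\subset I^*$, inequality \eqref{large} and the definition of $\rho_n$ give
\begin{equation}\label{tips}
r_{d_I}>L_I>|\varphi_\nu(d_I)|,\qquad r_{d_1},\,r_{d_2}\le\rho_n^{-2}<L_I .
\end{equation}
Thus $S_{d_1}$ and $S_{d_2}$ divide the set $\{|w|>L_I\}$ into two sectors. By \eqref{large} the connected set $\varphi_{\nu^*}(h(W_I))$ lies in one of them, and its closure meets $S_{d_I}$. Hence
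\begin{equation}\label{sector}
v_{\nu^*}(h(w))\in u\,v_\nu(I),\quad w\in W_I .
\end{equation}

\emph{The function $g$.} Let $c_0$ be the least of the numbers $1$ and $r_d/|\varphi_\nu(d)|$, where $d$ runs over the initial nodes. Take any $c$ with $0<|c|<c_0$ and $c/|c|=u$. By \eqref{tips} we have $|c\varphi_\nu(d)|<r_d$ for all nodes $d$. The starlike domain $c\varphi_\nu(\ZD)$ omits the point $c\varphi_\nu(d)$, and so it omits $S_d$. It follows that $c\varphi_\nu(\ZD)\subset\varphi_{\nu^*}(\ZD)$. We define the univalent function $g:\ZD\to W$ by
\begin{equation}\label{defg}
\varphi_{\nu^*}\circ h\circ g=c\,\varphi_\nu .
\end{equation}
By \eqref{sector},
\begin{equation}\label{dir}
g(z)\in W_I\quad\text{implies}\quad v_\nu(z)\in v_\nu(I).
\end{equation}

Let $z_j\to\zeta\in Z$. By (S2) and \eqref{defg} the points $h(g(z_j))$ accumulate only on $F$, and $F$ is covered by the interiors of the arcs $I^*$, $I\in\NN_n$. So for large $j$ we have $g(z_j)\in W_I$ with some $I\in\NN_n$. Since $v_\nu(z_j)\to v_\nu(\zeta)$, \eqref{dir} gives $I=I_n(\zeta)$ for large $j$. Conversely, if the condition in (a) holds, then $g(z_j)$ has no limit point in $W$, so $|z_j|\to1$. Now \eqref{dir} and \eqref{conv} give $z_j\to\zeta$. This proves (a).

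The ray from $0$ with direction $v_\nu(\zeta)$ meets $\varphi_\nu(\ZD)$ in an interval. By \eqref{conv} the preimage of this interval is a curve ending at $\zeta$. By \eqref{dir} it satisfies (b).

Let $\zeta\notin Z$. The point $c\varphi_\nu(\zeta)$ belongs to the closure of $\varphi_{\nu^*}(\ZD)$. It lies on no ray $S_d$: its direction is different if $\zeta\ne d$, and its modulus is less than $r_d$ if $\zeta=d$. So it belongs to $\varphi_{\nu^*}(\ZD)$, and the first part of (c) follows from \eqref{defg} and \eqref{sector}. If $P_\nu$ is continuous at $\zeta$, then $\varphi_\nu$ and $g$ have unrestricted limits at $\zeta$. If $g(z_j)\to g(\zeta)$, then $\varphi_\nu(z_j)\to\varphi_\nu(\zeta)\notin\varphi_\nu(\ZD)$, and $z_j\to\zeta$ by \eqref{conv}.
\end{proof}

\begin{lemma}\label{L3}
For every $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. Suppose that in Lemma \ref{L2} we have $\nu\ge(1-\delta)\lambda$, $P_\nu\le\delta$ at the initial nodes, and
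\begin{equation}\label{small}
\diam\Big(I\cup\bigcup_{J\subset I}Q_J\Big)\le\delta,\quad I\in\NN_1 .
\end{equation}
Then $g$ can be chosen so that $|g(z)-z|<\varepsilon$ on $\ZD$.
\end{lemma}
\begin{proof}
We use the preceding construction with $|c|=(1-\delta)c_0$. It is enough to show that $g(z)\to z$ uniformly for any sequence of data with $\delta\to0$.

Since $\ZD\subset W\subset(1+\delta)\ZD$, the Schwarz lemma gives $h'(0)\to1$ and $h(w)\to w$ locally uniformly in $\ZD$. Fix $r<1$. By \eqref{small} any $w\in W$ with $|w|>r$ can be joined to the circle $\{|w|=r\}$ by a curve in $W$ of diameter at most $1-r+\delta$. Applying \eqref{diam} and taking $r$ close to $1$, we get
\begin{equation}\label{hid}
\sup_{w\in W}|h(w)-w|\to0 .
\end{equation}
Hence $\max_{I\in\NN_1}\diam(I\cup I^*)\to0$. As $\nu^*(I^*)=\nu(I)$, both $\nu$ and $\nu^*$ tend weakly to $\lambda$, and (S3) applies to them.

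In particular, $\varphi_{\nu^*}(\ZD)$ contains a disc centred at $0$ of radius $1-o(1)$. So $r_d\ge1-o(1)$ uniformly in $d$, and $|c|\to1$. If $d$ is an initial node, the end points of $\Gamma_d$ are at distance $o(1)$ from $d$. Thus \eqref{rot} and (S3) give $u\to1$, and so $c\to1$.

The univalent function $\psi=h\circ g$ maps $\ZD$ into itself, $\psi(0)=0$, and $\psi'(0)=c$ by \eqref{defg}. Therefore $\psi(z)\to z$ locally uniformly. Since $\psi$ is injective, $|\psi(z)|\ge r-o(1)$ for $|z|\ge r$. It follows that $|\psi(z)|-|z|\to0$ uniformly in $\ZD$. By \eqref{defg} we have $v_{\nu^*}\circ\psi=uv_\nu$, so (S3) shows that $\psi(z)/|\psi(z)|-z/|z|\to0$ uniformly. Thus $\psi(z)\to z$ uniformly, and \eqref{hid} completes the proof.
\end{proof}

\section{Proofs of main theorems}
A \emph{block} is a nonempty set $A\subset\ZT$ with a partition $A=A^{(2)}\cup A^{(3)}\cup A^{(4)}$, where $A^{(3)}$ is a $G_\delta$ set, $A^{(4)}$ is a $G_{\delta\sigma}$ set, and both have zero capacity. We also require that one of the following holds:
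\begin{enumerate}[(I)]
\item $A$ is compact and nowhere dense;
\item $A$ is the whole circle, or a closed or half-open arc with two different end points; $A^{(3)}$ is dense in $A$; the end points that belong to $A$ lie in $A^{(2)}$.
\end{enumerate}

\begin{lemma}\label{L4}
For any block $A$ and any $\varepsilon>0$ there is a univalent function $g$ with $\sup|g|<1$ and $|g(z)-z|<\varepsilon$ on $\ZD$ such that
\begin{enumerate}[\rm 1)]
\item $A^{(k)}\subset U_k(g)$ for $k=2,3,4$;
\item all points of $\ZT\setminus A$ are simple points of $g$;
\item if $A$ is an arc and $b\in A$ is its end point, then $g(\zeta)$ has a limit as $\zeta\to b$, $\zeta\in\ZT\setminus A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may ignore the condition $\sup|g|<1$, since it can be achieved afterwards by multiplying $g$ by a constant close to $1$.

\emph{The measure and the net.} In case (I) choose in each complementary arc of $A$ a two-sided sequence tending to its ends, and let $X$ be the set of all these points. The set of limit points of $X$ is exactly $A$. In case (II) let $X$ be the set of end points of $A$, which is empty if $A=\ZT$. In both cases
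\begin{equation*}
K=A\cup X\ \text{ is compact, and }\ G=X\cup A^{(3)}\cup A^{(4)}\ \text{ is dense in } K.
\end{equation*}
Take $\mu$ from Lemma \ref{L1} and put $Z=\{\zeta\in\ZT:\,P_\mu(\zeta)=\infty\}$. Then $G\subset Z\subset K$ and $Z$ is a null set. Let $\delta$ be given by Lemma \ref{L3}. Choose a net $\NN$ with no nodes in $Z$ whose arcs are shorter than $\delta/2$. Put $\nu=(1-\theta)\lambda+\theta\mu$, where $\theta\in(0,\delta)$ is so small that $P_\nu=\theta P_\mu\le\delta$ at the initial nodes.

\emph{The amplitudes.} Let $D=\bigcap_iO_i\subset Z$, where $O_i$ are decreasing open sets. Denote by $\FF(D)$ the family of arcs $J\in\NN$ that meet $D$ and are, for some $i$, maximal among the arcs of generation at least $i$ contained in $O_i$. For a fixed $i$ these maximal arcs are disjoint and cover $D$. So a point of $Z$ lies in infinitely many arcs of $\FF(D)$ if and only if it belongs to $D$.

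Write $A^{(4)}=\bigcup_{j\ge1}D_j$ with $G_\delta$ sets $D_j$, and put $\FF_0=\FF(A^{(3)})$ and $\FF_j=\FF(D_j)$, $j\ge1$. In case (I) we add to $\FF_0$, for each $\xi\in X$, one arc $J_\xi\in\NN$ with $J_\xi\cap K=\{\xi\}$. If $A$ is a half-open arc, let $\ell:\ZT\to[0,1]$ be a continuous function vanishing only at the missing end point. Otherwise let $\ell\equiv1$. Define
\begin{equation*}
a(J)=\big(\sup\nolimits_J\ell\big)\cdot\max\{2^{-j}:\ J\in\FF_j\},\quad J\in\NN,
\end{equation*}
where the maximum of the empty set is $0$. Note that $a(J)=0$ if $J\cap Z=\varnothing$. For $\zeta\in Z$ put
\begin{equation*}
p(\zeta)=\limsup_{n\to\infty}a(I_n(\zeta)),\qquad q(\zeta)=\lim_{n\to\infty}\ \sup_{J\subset I_n(\zeta)}a(J).
\end{equation*}
The arcs $J_\xi$ do not meet $A$, so
\begin{equation}\label{p}
p=\ell\ \text{ on }A^{(3)},\qquad 0<p\le\ell/2\ \text{ on }A^{(4)},\qquad p=0\ \text{ on }A^{(2)}\cap Z.
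\end{equation}
Moreover,
\begin{equation}\label{q}
q=\ell>0\ \text{ on }A\cap Z,\qquad q=0\ \text{ on }X\setminus A.
\end{equation}
Indeed, $q\le\ell$ by continuity. If $\zeta\in A\cap Z$, then every $I_n(\zeta)$ contains an arc of $\FF_0$. In case (I) this is $J_\xi$ for any $\xi\in X\cap I_n(\zeta)$, and in case (II) we use the density of $A^{(3)}$. If $\xi\in X\setminus A$, then in case (I) $a(J)=0$ for all $J\subsetneq J_\xi$, and in case (II) $\ell(\xi)=0$.

\emph{The rooms.} We identify $(x,y)$ with the point $e^{\alpha x+iy}$, where $\alpha>0$ is small. Put $x_n=1-2^{1-n}$. Define intervals $Y_I=(y_I,y_I+7\eta_I)$ as follows. For $I\in\NN_1$ the arc $\{e^{iy}:y\in Y_I\}$ is the middle third of $I$, and in general
\begin{equation*}
Y_{I'}=(y_I+3\eta_I,\,y_I+4\eta_I),\qquad Y_{I''}=(y_I+5\eta_I,\,y_I+6\eta_I).
\end{equation*}
For $I\in\NN_n$ let $Q_I$ be the union of the two rectangles
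\begin{equation*}
(x_n,x_{n+1})\times Y_I,\qquad \big(x_n,\,1+a(I)+2^{-n}\big)\times(y_I,\,y_I+2\eta_I),
\end{equation*}
from which the slit $[x_n,1+a(I)]\times\{y_I+\eta_I\}$ is removed. Put
\begin{equation*}
\tau_I=\{x_n\}\times[\,y_I+\eta_I/3,\ y_I+2\eta_I/3\,].
\end{equation*}
Thus $Q_I$ is a column with a long arm at its bottom, and the arm is split lengthwise by the slit. The entrance $\tau_I$ is on the left side of the column, below the slit. The exits $\tau_{I'},\tau_{I''}$ are on the right side of the column, above the arm. This is a system of rooms, and \eqref{small} holds if $\alpha$ is small. Let $g$ be given by Lemmas \ref{L2} and \ref{L3}.

\emph{The cluster sets.} For $\zeta\in Z$ let $y(\zeta)$ be the common point of the intervals $Y_{I_n(\zeta)}$, and put $\Sigma(\zeta,t)=[1,1+t]\times\{y(\zeta)\}$. This segment meets neither $\overline\ZD$ nor the closure of any room, so it lies outside $W$. We claim that
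\begin{equation}\label{clus}
\Pi(g,\zeta)=\Sigma(\zeta,p(\zeta)),\qquad C(g,\zeta)=\Sigma(\zeta,q(\zeta)),\qquad\zeta\in Z .
\end{equation}
Lemma \ref{L2}(a) gives $C(g,\zeta)\subset\Sigma(\zeta,q(\zeta))$. Take any curve in $\ZD$ from $0$ to $\zeta$. By (a) its image crosses all the gates $\sigma_{I_n(\zeta)}$, which tend to $(1,y(\zeta))$. To get from one gate to the next it has to go round the slit. So it contains a point of $Q_{I_n(\zeta)}$ with $x>1+a(I_n(\zeta))$. By (a) the preimages of all these points tend to $\zeta$ as $n\to\infty$. The cluster set along the curve is connected, hence it contains $\Sigma(\zeta,p(\zeta))$. For the curve from Lemma \ref{L2}(b) the opposite inclusion also holds. This proves the first equality in \eqref{clus}.

We have also shown that for every $J$ meeting $Z$ the set $g(\ZD)$ contains a point of $Q_J$ with $x>1+a(J)$. This applies to all $J$ with $a(J)>0$. By (a) it follows that $(1+q(\zeta),y(\zeta))\in C(g,\zeta)$, and connectedness gives the second equality.

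Relations \eqref{p}--\eqref{clus} prove 1) for the points of $A\cap Z$. A point $\zeta\in A\setminus Z$ belongs to $A^{(2)}$, and by Lemma \ref{L2}(c) $g$ has a radial limit $g(\zeta)\in W$. On the other hand, $\zeta$ is a limit of points of $Z$, whose cluster sets lie outside $W$. So $C(g,\zeta)$ contains a point outside $W$, and $\zeta\in U_2(g)$.

The points of $\ZT\setminus K$ are simple by Lemma \ref{L2}(c). Let $\xi\in X\setminus A$. By \eqref{q} and \eqref{clus}, $g$ has the limit $(1,y(\xi))$ at $\xi$. For $I=I_n(\xi)$ the set $\{x>x_n,\ y\in Y_I\}$ is a neighbourhood of this limit, and its intersection with $W$ lies in $W_I$. So $\xi$ is simple by Lemma \ref{L2}(a). This proves 2).

Finally, let $b$ be as in 3). Then $b\in Z$ and $p(b)=0$. As $\zeta\to b$, $\zeta\notin A$, the point $g(\zeta)\in W$ approaches the segment $C(g,b)$. Hence $g(\zeta)\in Q_J\cup\sigma_J$, where the generation of $J=J(\zeta)$ tends to infinity, and $\zeta\in J$ by Lemma \ref{L2}(c). Such a short arc $J$ either contains $b$ or misses $K$. Therefore $a(J)\to0$, and $g(\zeta)\to(1,y(b))$.
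\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Necessity.} This part is classical, and we recall the argument. We use the chordal metric. The set $U_1(f)$ is the set where the oscillation of $f$ vanishes, so it is a $G_\delta$ set. For a rational $r\in(0,1)$ and discs $V,V'$ from a countable base with $\overline V\subset V'$, the set
\begin{equation*}
\{\zeta:\ C(f,\zeta)\cap\overline V\ne\varnothing,\ f(t\zeta)\notin V'\text{ for all }t\in[r,1)\}
\end{equation*}
is closed and contains no arc. The union of these sets is $U_2(f)\cup U_4(f)$, which gives (ii). We have $\diam\Pi(f,\zeta)\ge1/j$ if and only if for every $n$ there are $r,r'\in(1-1/n,1)$ such that the distance between $f(r\zeta)$ and $f(r'\zeta)$ exceeds $1/j-1/n$. This is a $G_\delta$ condition on $\zeta$. Together with Theorem \ref{TA} it gives (iii).

\emph{Decomposition into blocks.} Now assume (i)--(iii), and let $0<\varepsilon<1/2$. The set $E_4=(E_3\cup E_4)\setminus(E_1\cup E_3)$ is a $G_{\delta\sigma}$ set. If $A$ is a $G_\delta$ set disjoint from $E_1$, then $A\cap E_3=A\cap(E_1\cup E_3)$ is a $G_\delta$ set. The set $E_3$ is dense in every arc that misses $E_1$, by (ii), and so is $E_2$, by (iii). All blocks below have the partition $A^{(k)}=A\cap E_k$. If $E_1=\varnothing$, then $\ZT$ is a block and Lemma \ref{L4} gives the result. So let $E_1\ne\varnothing$.

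Let $O$ be the interior of $\ZT\setminus E_1$. The set $\ZT\setminus(E_1\cup O)$ is an increasing union of nowhere dense compact sets. The difference of two such sets is a countable disjoint union of compact sets. So $\ZT\setminus(E_1\cup O)$ is a disjoint union of at most countably many blocks of type (I). In each component of $O$ take an increasing sequence $b_i\in E_2$, $i\in\mathbb Z$, tending to the ends of the component. It divides the component into the blocks
\begin{equation*}
[b_0,b_1],\qquad (b_i,b_{i+1}],\qquad [b_{-i},b_{-i+1}),\qquad i\ge1 .
\end{equation*}
Arrange all the blocks in a sequence so that each half-open arc comes after the block containing its missing end point. Then the union of any initial segment of the sequence is compact. Split each block of type (I) into finitely many compact parts lying in the interiors of disjoint closed arcs that miss all earlier blocks.

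We obtain disjoint blocks $A_1,A_2,\ldots$ with union $\ZT\setminus E_1$ such that the sets $B_m=A_1\cup\dots\cup A_m$ are compact; we put $B_0=\varnothing$. For each $m\ge0$ there is a closed arc $T_m\ne\ZT$ with $A_{m+1}\subset\Int T_m$ and with the following property. If $A_{m+1}$ is compact, then $T_m\cap B_m=\varnothing$. If $A_{m+1}$ is a half-open arc with missing end point $b$, then $T_m\cap B_m=\{b\}$, and $b$ is an end point both of $T_m$ and of an arc that is a component of $B_m$.

We say that a bounded univalent function $f$ is \emph{correct on $B_m$} if
\begin{enumerate}[(C1)]
\item $B_m\cap E_k\subset U_k(f)$ for $k=2,3,4$;
\item all points of $\ZT\setminus B_m$ are simple points of $f$;
\item if $b$ is an end point of a nondegenerate component of $B_m$, then $f(\zeta)$ has a limit as $\zeta\to b$, $\zeta\in\ZT\setminus B_m$.
\end{enumerate}
The function $f_0(z)=z$ is correct on $B_0$.

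\emph{Adding a block.} Let $f_m$ be correct on $B_m$ and let $\varepsilon_m>0$. We construct a function $f_{m+1}$ that is correct on $B_{m+1}$ and satisfies $|f_{m+1}-f_m|\le\varepsilon_m$.

By (C2) the boundary function of $f_m$ is continuous and injective on $T_m\setminus B_m$. If $T_m\cap B_m=\{b\}$, extend it to $b$ by (C3). The new value lies in $C(f_m,b)$, so injectivity is preserved. We get a homeomorphism of $T_m$ onto a Jordan arc $\Gamma$ disjoint from $f_m(\ZD)$. Let $\Omega$ be the union of $\widehat\ZC\setminus\Gamma$ and the two end points of $\Gamma$. Since the points of $\Int T_m$ are simple,
\begin{equation}\label{inside}
C(f_m,\zeta)\subset\Omega,\quad\zeta\in\ZT\setminus\Int T_m .
\end{equation}

Let $\kappa$ map $\ZD$ conformally onto $\widehat\ZC\setminus\Gamma$. It extends continuously to $\overline\ZD$, and each end point of $\Gamma$ has exactly one preimage, since it is not a cut point of $\Gamma$ (see \cite[Ch.~2]{Pom}). Call these preimages $t_1,t_2$. Then $\kappa^{-1}$ is a homeomorphism of $\Omega$ onto $\ZD\cup\{t_1,t_2\}$.

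The function $s=\kappa^{-1}\circ f_m$ maps $\ZD$ into $\ZD$, and $|s(z)|\to1$ as $z$ tends to a point of $\Int T_m$. By reflection $s$ extends analytically across $\Int T_m$, with nonvanishing derivative there. Since $\kappa\circ s=f_m$, it maps $\Int T_m$ homeomorphically onto an open arc with end points $t_1,t_2$. This map is locally bi-Lipschitz, so it preserves zero capacity. Hence $s(A_{m+1})$, with the image partition, is a block, and it contains neither $t_1$ nor $t_2$. Apply Lemma \ref{L4} to this block and put
\begin{equation*}
f_{m+1}=\kappa\circ g\circ s=H_m\circ f_m,\qquad H_m=\kappa\circ g\circ\kappa^{-1}.
\end{equation*}
The map $\kappa$ is uniformly continuous in the chordal metric and $f_m=\kappa\circ s$ is bounded. So if $g$ is close enough to the identity, $f_{m+1}$ is a bounded univalent function and $|f_{m+1}-f_m|\le\varepsilon_m$.

The points $t_1,t_2$ are simple for $g$, and $\overline{g(\ZD)}\subset\ZD$. Therefore $H_m$ is continuous and injective on $\Omega$. By \eqref{inside}, for $\zeta\notin\Int T_m$ we have
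\begin{equation}\label{old}
C(f_{m+1},\zeta)=H_m(C(f_m,\zeta)),\qquad \Pi(f_{m+1},\zeta)=H_m(\Pi(f_m,\zeta)).
\end{equation}
If $\zeta\in\Int T_m$, then $s$ maps a neighbourhood of $\zeta$ in $\overline\ZD$ homeomorphically onto a neighbourhood of $s(\zeta)$ in $\overline\ZD$. With Lindel\"of's theorem this gives
\begin{equation}\label{new}
C(f_{m+1},\zeta)=\kappa\big(C(g,s(\zeta))\big),\qquad \Pi(f_{m+1},\zeta)=\kappa\big(\Pi(g,s(\zeta))\big).
\end{equation}
Relations \eqref{old} and \eqref{new} imply (C1) for $f_{m+1}$. Condition (C3) follows from the continuity of $H_m$ if the end point lies in $B_m$, and from part 3) of Lemma \ref{L4} if it lies in $A_{m+1}$.

To check (C2), let $\zeta\notin B_{m+1}$. Then $s$ has a limit $s(\zeta)$, which is either a point of $\ZD$ or a simple point of $g$. So $f_{m+1}$ has a limit at $\zeta$. If $f_{m+1}(z_j)\to f_{m+1}(\zeta)$, we obtain successively
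\begin{equation*}
g(s(z_j))\to g(s(\zeta)),\quad s(z_j)\to s(\zeta),\quad f_m(z_j)\to f_m(\zeta),\quad z_j\to\zeta .
\end{equation*}
Thus $f_{m+1}$ is correct on $B_{m+1}$.

\emph{Passage to the limit.} We take $\varepsilon_0<\varepsilon/2$ and $\varepsilon_n\le\varepsilon_{n-1}/2$. If there are finitely many blocks, the last function $f_m$ has the required properties. Otherwise we use a standard device for making a limit of homeomorphisms injective. The sets
\begin{equation*}
X_m=\bigcup_{\zeta\in B_m}C(f_m,\zeta)
\end{equation*}
are compact. By \eqref{old}, $H_m$ maps $X_m$ homeomorphically into $X_{m+1}$, and $|H_m(w)-w|\le\varepsilon_m$ on $X_m$. For $m\le n$ put $H_{m,n}=H_{n-1}\circ\dots\circ H_m$ on $X_m$, where $H_{n,n}$ is the identity. These maps are known before $\varepsilon_n$ is chosen. So by compactness we can also require that
\begin{equation}\label{inj}
|H_{m,n}(w)-H_{m,n}(w')|>4\varepsilon_n
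\end{equation}
whenever $m\le n$, $w,w'\in X_m$ and $|w-w'|\ge2^{-n}$. Since $\sum_{j\ge n}\varepsilon_j\le2\varepsilon_n$, the maps $H_{m,n}$ converge uniformly on $X_m$, and by \eqref{inj} their limit $H_{m,\infty}$ is injective.

The functions $f_n$ converge uniformly on $\ZD$ to a function $f$ with $|f(z)-z|<\varepsilon$. It is not constant, so it is univalent by Hurwitz's theorem. If $\zeta\in E_1$, then each $f_n$ has a limit at $\zeta$, and hence $\zeta\in U_1(f)$. Let $\zeta\in B_m$. Under uniform convergence both the full and the radial cluster sets converge in the Hausdorff metric. So \eqref{old} gives
\begin{equation*}
C(f,\zeta)=H_{m,\infty}(C(f_m,\zeta)),\qquad\Pi(f,\zeta)=H_{m,\infty}(\Pi(f_m,\zeta)).
\end{equation*}
Thus $\zeta$ is of the same kind for $f$ as for $f_m$. We have proved that $E_k\subset U_k(f)$ for all $k$. Both families are partitions of $\ZT$, so they coincide.
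\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Clearly 3) implies 2). The implication 2)$\Rightarrow$1) was proved above; if only finite limits are admitted, the same argument works with the Euclidean metric.

Assume 1) and write $E=\bigcup_jD_j$ with $G_\delta$ sets $D_j$. Put
\begin{equation*}
B=\bigcup_j\overline{D_j},\qquad N=\bigcup_j\big(\overline{D_j}\setminus D_j\big).
\end{equation*}
Each $\overline{D_j}\setminus D_j$ is an $F_\sigma$ set without interior points. So $N$ is an $F_\sigma$ set of the first category, and $B\setminus E\subset N\subset B$. The sets
\begin{equation*}
E_1=\ZT\setminus B,\quad E_2=B\setminus E,\quad E_3=E\setminus N,\quad E_4=E\cap N
\end{equation*}
satisfy (i)--(iii), because $E_1\cup E_3=\ZT\setminus N$ and $E_3\cup E_4=E$. Theorem \ref{T1} gives 3).

A bounded univalent function $\sum a_nz^n$ has an image of finite area, so $\sum n|a_n|^2<\infty$. By Fej\'er's Tauberian theorem \cite{Fej}, such a series converges at $\zeta\in\ZT$ if and only if its sum has a radial limit at $\zeta$. Hence 3) and 4) are equivalent.
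\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $E\ne\varnothing$. Take $\mu$ from Lemma \ref{L1} with $K=\ZT$ and $G=E$, and put $\nu=(\lambda+\mu)/2$. Choose a net at whose nodes $P_\nu$ is finite. For $I\in\NN_n$ put
\begin{equation*}
Q_I=\{rt:\ 2-2^{1-n}<r<2-2^{-n},\ t\in\gamma(I)\},
\end{equation*}
and let $\tau_I$ be the closed middle third of the inner circular side of $Q_I$. Since $\gamma$ preserves orientation, this is a system of rooms. We have $W\subset2\ZD$, and for $\zeta\in E$ the sets $W_{I_n(\zeta)}$ shrink to the point $2\gamma(\zeta)$. By Lemma \ref{L2}(a) the function $f=g/2$ has the required property.
\end{proof}

\section{Remark on the topological distribution of prime ends}
The prime ends of a simply connected domain form a topological circle. One may ask how the four kinds can be distributed on it when the conformal parametrization is disregarded. Theorem \ref{T1} answers this form of the problem as well.

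\begin{theorem}\label{T4}
Let $E_1,E_2,E_3,E_4$ be disjoint sets with union $\ZT$. There exist a univalent function $f$ and a homeomorphism $\gamma$ of $\ZT$ with $E_k=\gamma(U_k(f))$, $k=1,2,3,4$, if and only if conditions {\rm (i)} and {\rm (ii)} hold, $E_3\cup E_4$ is a $G_{\delta\sigma}$ set, and $E_1\cup E_2$ is uncountable in every arc.
\end{theorem}
\begin{proof}
The necessity follows from Theorem \ref{T1}, since sets of zero capacity are null sets. For the sufficiency it is enough to find $\gamma$ such that $\gamma^{-1}(E_3\cup E_4)$ has zero capacity. Take a dense $G_\delta$ set of zero capacity. Its complement is the union of nowhere dense compact sets $\varnothing=F_0\subset F_1\subset\cdots$. We construct sense-preserving homeomorphisms $\gamma_n$ with $\gamma_n(F_n)\subset E_1\cup E_2$, starting from the identity $\gamma_0$.

Given $\gamma_n$, divide $\ZT\setminus F_n$ into a locally finite family of closed arcs $J$ with end points outside $F_{n+1}$, such that $J$ and $\gamma_n(J)$ are shorter than $2^{-n}$. The set $F_{n+1}\cap J$ is contained in a Cantor set lying in $\Int J$. The uncountable Borel set $(E_1\cup E_2)\cap\Int\gamma_n(J)$ contains a Cantor set. Let $\gamma_{n+1}$ be a sense-preserving homeomorphism of $J$ onto $\gamma_n(J)$ taking the first Cantor set onto the second, and let $\gamma_{n+1}=\gamma_n$ on $F_n$.

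Both $\gamma_n$ and $\gamma_n^{-1}$ converge uniformly, so $\gamma=\lim\gamma_n$ is a homeomorphism. It maps every $F_n$ into $E_1\cup E_2$. Hence $\gamma^{-1}(E_3\cup E_4)$ lies in the chosen set of zero capacity.
\end{proof}

\end{document}
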